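\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\Heis}{\operatorname{Heis}}

\title[K\"uhnel's conjecture and pictures]{K\"uhnel's conjecture, pictures, and Heisenberg solutions of incidence systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
K\"uhnel's conjecture bounds the size of a complete $k$-dimensional complex
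embedded in a $2k$-manifold in terms of the middle Betti number of the manifold.
Adiprasito proved it for piecewise linear embeddings. We prove it for all
topological embeddings, and also for almost embeddings, $\Z_2$-embeddings, and
their homological versions, in an arbitrary topological manifold. We prove the
Gr\"unbaum--Kalai--Sarkaria inequality in the same generality. In particular, a
$2$-complex that embeds topologically in $\R^4$ has at most four times as many
triangles as edges. For graphs, we show that Euler's bound on the number of edges
holds for drawings in which nonadjacent edges cross evenly. This determines the
$\Z_2$-genus of all complete and complete bipartite graphs. The proofs resemble the
approach to Arkhipov's theorem through graph incidence groups and pictures, with
the magic square and magic pentagram replaced by a vector space of solutions in a
Heisenberg group.
\end{abstract}

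\maketitle

\section{Introduction}\label{sec:intro}

By Euler's formula, a simple graph with $n \geq 3$ vertices that embeds in a
surface of Euler genus $g$ has at most $3(n-2+g)$ edges. For complete graphs this
is Heawood's inequality. Two conjectures extend these facts to $k$-dimensional
simplicial complexes in $2k$-manifolds. Let $f_i(X)$ be the number of
$i$-dimensional faces of a complex $X$, let $\Delta_n^{(k)}$ be the $k$-skeleton
of the $n$-simplex, and let $\beta_k(M) = \dim H_k(M;\Z_2)$. The conjecture of
Gr\"unbaum, Kalai, and Sarkaria \cite{Gru70,Kal02} says that
$f_k(X) \leq (k+2) f_{k-1}(X)$ whenever $X$ embeds in $\R^{2k}$. K\"uhnel
\cite{Kuh94} conjectured that if $\Delta_n^{(k)}$ embeds in a closed
$(k-1)$-connected $2k$-manifold $M$, then
\begin{equation}\label{eq:kuhnel}
    \binom{n-k-1}{k+1} \leq \binom{2k+1}{k+1} \beta_k(M).
\end{equation}
Equality holds for the $7$-vertex torus and the $9$-vertex complex projective
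plane, among other examples.

Adiprasito \cite{Adi18} proved both inequalities for piecewise linear (PL)
embeddings, by applying a Lefschetz theorem to a triangulation of the manifold
containing the complex. For $k \geq 3$, topological embeddings in a PL manifold
can be approximated by PL embeddings \cite{Bry72}, but that theorem does not cover
$2$-complexes in $4$-manifolds. There is also no triangulation to work with for
two weaker notions which arise in Helly-type theorems and graph drawing. An
\emph{almost embedding} is a continuous map under which disjoint faces have
disjoint images. A \emph{$\Z_2$-embedding} is a general position map under which
disjoint $k$-faces cross an even number of times. These maps cannot always be
replaced by embeddings, even in $\R^4$ \cite{FKT94} or on a surface \cite{FK19a}.

The bounds we know of that avoid triangulations are much weaker than the
conjectured ones. Inequality \eqref{eq:kuhnel} asks for $\beta_k(M)$ to grow like
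$n^{k+1}$. Goaoc, Mabillard, Pat\'ak, Pat\'akov\'a, Tancer, and Wagner \cite{GMP17}
proved linear growth. Pat\'ak and Tancer \cite{PT24} improved their bound to
$n \leq 2k+1+(k+1)\beta_k(M)$, and Dzhenzher and Skopenkov \cite{DS22} proved
quadratic growth. For $2$-complexes in $\R^4$ with $n$ vertices, Parsa \cite{Par18}
bounded the number of triangles by $O(n^{8/3})$, where the conjecture gives
$O(n^2)$.

In this paper we prove both inequalities, with the conjectured constants, for all
of these maps. We use a common generalization which we call a \emph{picture}
(Definition \ref{def:picture}). Roughly, a picture of $X$ in $M$ represents each
vertex by an odd number of points and each face by a chain, so that disjoint faces
have even intersection. Embeddings, almost embeddings, and $\Z_2$-embeddings are
all pictures. Throughout, $k \geq 1$ and $M$ is a connected topological
$2k$-manifold without boundary. It need not be compact, orientable, triangulable,
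or simply connected.

\begin{theorem}\label{thm:kuhnel}
    If $n \geq k+1$ and $\Delta_n^{(k)}$ has a picture in $M$, then inequality
    \eqref{eq:kuhnel} holds.
\end{theorem}

\begin{theorem}\label{thm:gks}
    If a $k$-dimensional complex $X$ has a picture in $M$, then
    \begin{equation*}
        f_k(X) \leq (k+2) f_{k-1}(X) + \binom{2k+1}{k+1} \beta_k(M).
    \end{equation*}
    In particular, $f_2(X) \leq 4 f_1(X)$ if $X$ embeds topologically in $\R^4$.
\end{theorem}

The constants improve for the higher-dimensional analogues of bipartite graphs.
For embeddings in the sphere, the first inequality below was conjectured by Kalai,
Nevo, and Novik \cite{KNN16}.

\begin{theorem}\label{thm:balanced}
    Suppose that $X$ has a picture in $M$, and that the vertices of $X$ can be
    coloured with $k+1$ colours so that no face repeats a colour. Then
    $f_k(X) \leq 2 f_{k-1}(X) + 2^k \beta_k(M)$. If $X$ is the join of $k+1$
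    discrete sets of sizes $n_0,\ldots,n_k \geq 2$, then
    $\prod_{i} (n_i - 2) \leq 2^k \beta_k(M)$.
\end{theorem}

For graphs, $\Z_2$-embeddings are called \emph{independently even drawings}. The
\emph{$\Z_2$-genus} of a graph is the least genus of an orientable surface on
which it has such a drawing. The \emph{Euler $\Z_2$-genus} is defined in the same
way from the Euler genus of all surfaces \cite{SS13}. These drawings have no faces
to count, so Euler's formula does not apply. Fulek and Kyn\v{c}l determined both
parameters for $K_{3,n}$ \cite{FK22}. For $n \geq m \geq 3$ they showed that the
Euler $\Z_2$-genus of $K_{m,n}$ is at least $(m-2)(n-2)/2 - (m-3)$ \cite{FK19b}.
We recover Euler's bounds exactly:

\begin{theorem}\label{thm:euler}
    Let $G$ be a simple graph with $n \geq 3$ vertices and an independently even
    drawing on a surface of Euler genus $g$. Then $G$ has at most $3(n-2+g)$
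    edges, and at most $2(n-2+g)$ edges if it is bipartite.
\end{theorem}

\begin{cor}\label{cor:genus}
    For every complete graph and every complete bipartite graph, the
    $\Z_2$-genus equals the genus, and the Euler $\Z_2$-genus equals the Euler
    genus.
\end{cor}

Our method resembles the proof of Arkhipov's theorem \cite{Ark12} given by
Paddock, Russo, Silverthorne, and Slofstra \cite{PRSS22}. They study a group
attached to a graph, with one involution for each edge and a central element $J$.
A planar picture of the graph forces $J=1$. On the other hand, a $K_{3,3}$ or
$K_5$ minor gives a homomorphism to a central product of dihedral groups in which
$J$ survives. These two homomorphisms are the magic square and magic pentagram of
quantum information.

Our argument has two similar halves, but takes linear combinations in place of
minors. The magic pentagram makes sense over any field of characteristic two, and
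it has an analogue in dimension $k$ on any $2k+3$ vertices. We add these solutions
together so that the faces missing from $X$ cancel. The result is a vector space
of solutions for $X$, which is large when $X$ has many faces. Over a field of
rational functions, $J$ survives in every nonzero member of this space. A picture
in $M$, however, forces $J$ to vanish on a subspace of codimension at most
$\binom{2k+1}{k+1}\beta_k(M)$. Comparing these statements proves the theorems.

Several ideas come from earlier work. The vector space is a space of
stresses, in the exterior algebra form used by Tay, White, and Whiteley
\cite{TWW95}. The relevance of stresses to these conjectures is central to
\cite{Kal02,Adi18}. Our proof that $J$ survives uses the method of Papadakis and
Petrotou \cite{PP20}, who show that a quadratic form in characteristic two is
anisotropic by differentiating it (see also \cite{APP21,KX23}). They apply this
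method to the face ring of a sphere, while we apply it to van Kampen's
obstruction. The comparison of that obstruction with the intersection form of $M$
follows \cite{FK19b,PT24,DS22}.

We define solutions in Section \ref{sec:solutions} and relate them to pictures in
Section \ref{sec:pictures}. The solutions we need are constructed in Section
\ref{sec:stresses}. Section \ref{sec:proofs} contains the proofs of the results
above, and Section \ref{sec:open} lists two open problems.

\section{Incidence systems and Heisenberg solutions}\label{sec:solutions}

In this section we define the solutions used in the rest of the paper, and explain
how they generalize representations of graph incidence groups.

Complexes are finite, their vertices are linearly ordered, and we identify a face
with its set of vertices. A \emph{$k$-complex} is a complex of dimension at most
$k$. Chains have coefficients in $\Z_2$ or in a vector space over $\Z_2$, so there
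are no signs. We write $K$ for a field of characteristic two, and extend
$\Z_2$-linear maps to $K$ without comment.

Two $k$-faces $\sigma,\tau$ \emph{alternate} if they are disjoint and their $2k+2$
vertices, listed in order, belong to them alternately. Set $\nu(\sigma,\tau)=1$ if
they alternate, and $\nu(\sigma,\tau)=0$ otherwise. Place the vertices in order on
the moment curve in $\R^{2k}$ and extend linearly. Any $2k+1$ points of this curve
are affinely independent, and the Radon partition of $2k+2$ points is the
alternating one. Hence disjoint faces of total dimension less than $2k$ have
disjoint images, and disjoint $k$-faces cross exactly $\nu(\sigma,\tau)$ times. We
call this map the \emph{standard drawing}.

\begin{defn}\label{def:solution}
    A \emph{Heisenberg solution} $s=(\xi,\eta)$ of a $k$-complex $X$ assigns
    vectors $\xi_\sigma,\eta_\sigma \in K^q$ to each $k$-face $\sigma$, so that
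    \begin{enumerate}
        \item $\xi_\sigma \cdot \eta_\sigma = 0$ for every $\sigma$,
        \item $[\sigma,\tau] := \xi_\sigma \cdot \eta_\tau + \xi_\tau \cdot \eta_\sigma$
            is zero whenever $\sigma \cap \tau \neq \emptyset$, and
        \item $\sum_{\sigma \supset \rho} \xi_\sigma = \sum_{\sigma \supset \rho} \eta_\sigma = 0$
            for every $(k-1)$-face $\rho$.
    \end{enumerate}
    Its \emph{central value} is
    $J(s) = \sum_{\{\sigma,\tau\}} \nu(\sigma,\tau) [\sigma,\tau] \in K$, where
    the sum is over unordered pairs of $k$-faces.
\end{defn}

Condition (3) says that the coordinates $\xi^1,\ldots,\xi^q$ and
$\eta^1,\ldots,\eta^q$ are $k$-cycles of $X$.

\subsection{Graph incidence groups}

Let $G$ be a simple graph, and let $b : V(G) \to \Z_2$. The \emph{graph incidence
group} $\Gamma(G,b)$ of \cite{PRSS22} is generated by involutions $x_e$, for
$e \in E(G)$, and a central element $J$ with $J^2=1$. The generators at each
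vertex $v$ commute, and their product is $J^{b(v)}$. Let $\Heis_q(K)$ be the set
$K^q \times K^q \times K$ with multiplication
\begin{equation*}
    (\xi,\eta,a)(\xi',\eta',a') = (\xi+\xi',\ \eta+\eta',\ a+a'+\xi\cdot\eta').
\end{equation*}
The following proposition accounts for our terminology.

\begin{prop}\label{prop:group}
    Suppose that $G$ is connected and $\sum_v b(v)=1$. For every Heisenberg
    solution $s=(\xi,\eta)$ of $G$, there are elements $a_e \in K$ and a
    homomorphism $\Gamma(G,b) \to \Heis_q(K)$ sending
    $x_e \mapsto (\xi_e,\eta_e,a_e)$ and $J \mapsto (0,0,J(s))$.
\end{prop}
\begin{proof}
    For any choice of the $a_e$, the elements $y_e = (\xi_e,\eta_e,a_e)$ square to
    the identity by (1). Their commutators are $(0,0,[e,f])$, so those at a common
    vertex commute by (2). By (3), their product at $v$ is
    $(0,0,t_v + \sum_{e \ni v} a_e)$, where $t_v$ does not depend on the $a_e$.
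    Put $t = \sum_v t_v$. Since $G$ is connected and $\sum_v (t_v + b(v)t) = 0$,
    we can choose the $a_e$ so that the product at each $v$ is $(0,0,b(v)t)$. This
    gives a homomorphism with $J \mapsto (0,0,t)$.

    To find $t$, we argue as in \cite[Lemma 4.4]{PRSS22}. Take a standard drawing
    with no triple crossings, and turn each crossing into a vertex. We get a plane
    graph with edges labelled by the $y_e$, in which the cyclic product at every
    vertex is central. At a crossing of $e$ and $f$ this product is
    $(y_ey_f)^2 = (0,0,[e,f])$. By van Kampen's lemma, the product of all these
    central elements is the identity. Thus $t = J(s)$.
\end{proof}

\subsection{Cap products}

When $k>1$, a solution also gives solutions in lower dimensions. Let $\theta$ be a
$\Z_2$-valued $j$-cocycle on $X$. The cap product with $\theta$ sends a face
$v_0 < \cdots < v_i$ to $\theta(v_0,\ldots,v_j)\,\{v_j,\ldots,v_i\}$, and to zero
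if $i<j$. It is a chain map which lowers dimension by $j$, and it sends each face
to a multiple of one of its subfaces.

\begin{lemma}\label{lem:cap}
    If $s=(\xi,\eta)$ is a Heisenberg solution of $X$ and $0<j<k$, then
    $s \frown \theta := (\xi \frown \theta, \eta \frown \theta)$ is a Heisenberg
    solution of the $(k-j)$-skeleton of $X$.
\end{lemma}
\begin{proof}
    Condition (3) holds because the cap product is a chain map. The vectors
    assigned to a $(k-j)$-face $\rho$ are $\sum_{\sigma \in A} \xi_\sigma$ and
    $\sum_{\sigma \in A} \eta_\sigma$, for a set $A$ of $k$-faces containing
    $\rho$. Their dot product is a sum of terms $\xi_\sigma \cdot \eta_\sigma$ and
    $[\sigma,\tau]$ with $\sigma,\tau \in A$, all of which vanish. Similarly, if
    $\rho$ meets $\rho'$, then $[\rho,\rho']$ is a sum of terms $[\sigma,\tau]$ in
    which $\sigma$ meets $\tau$.
\end{proof}

\section{Pictures and a van Kampen lemma}\label{sec:pictures}

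In this section we show that a picture of $X$ in $M$ expresses the central value
of a solution through the intersection form of $M$.

Let $C_*(X)$ and $S_*(M)$ be the simplicial and singular chain complexes over
$\Z_2$, and let $D \subset M \times M$ be the diagonal. We use the Thom
isomorphism for topological manifolds \cite[Chapter VIII]{Dol80}: the group
$H_i(M \times M, M \times M \setminus D;\Z_2)$ is zero for $i<2k$ and is $\Z_2$
for $i=2k$. If $x$ and $y$ are $k$-chains, and the support of each misses the
boundary of the other, then $x \times y$ is a relative cycle. Its class is the
\emph{intersection number} $x \cdot y \in \Z_2$. On cycles this gives the usual
symmetric intersection form. For transverse chains it is the parity of the number
of crossings.

\begin{defn}\label{def:picture}
    A \emph{chain drawing} of a $k$-complex $X$ in $M$ is a chain map
    $\phi : C_*(X) \to S_*(M)$ such that
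    \begin{enumerate}
        \item each vertex is sent to a sum of an odd number of points, and
        \item $\phi(\sigma)$ and $\phi(\tau)$ have disjoint supports whenever
            $\sigma \cap \tau = \emptyset$ and $\dim\sigma + \dim\tau < 2k$.
    \end{enumerate}
    It is a \emph{picture} if, in addition, $\phi(\sigma) \cdot \phi(\tau) = 0$
    for all disjoint $k$-faces $\sigma$ and $\tau$.
\end{defn}

\begin{example}
    The chain map induced by an embedding, an almost embedding, or a
    $\Z_2$-embedding is a picture. So is a homological almost embedding in the
    sense of \cite{GPP17}. A closed picture over a graph in the sense of
    \cite{PRSS22}, in which every vertex label occurs an odd number of times,
    gives a picture in the plane: send each vertex or edge to the sum of the
    vertices or edges carrying its label.
\end{example}

The next lemma plays the role of \cite[Lemma 4.3]{PRSS22}. Its hypothesis on cap
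products is empty for graphs. In higher dimensions, it allows us to make no
assumptions about the homology of $M$ below the middle dimension.

\begin{lemma}[van Kampen lemma]\label{lem:vk}
    Let $s=(\xi,\eta)$ be a Heisenberg solution of a $k$-complex $X$. Suppose that
    $J(s \frown \theta)=0$ for every $j$-cocycle $\theta$ with $0<j<k$. If $\phi$
    is a picture of $X$ in $M$, then
    \begin{equation*}
        J(s) = \sum_{i=1}^q \phi(\xi^i) \cdot \phi(\eta^i).
    \end{equation*}
\end{lemma}

For the proof we recall some equivariant homology. If $A$ is a chain complex with
an involution $t$, let $B(A) = \bigoplus_{i \geq 0} e_i \otimes A$, where $e_i$
has degree $i$ and
\begin{equation*}
    \partial(e_i \otimes x) = e_i \otimes \partial x + e_{i-1} \otimes (1+t)x,
    \qquad e_{-1}=0.
\end{equation*}
For us $t$ always exchanges two factors. We need three standard facts.
\begin{enumerate}[(a)]
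    \item Chain homotopic maps $A \to A'$ induce chain homotopic maps
        $B(A \otimes A) \to B(A' \otimes A')$ \cite[Lemma 1.1]{May70}.
    \item The shuffle cross product $S_*(M) \otimes S_*(M) \to S_*(M \times M)$
        commutes with $t$. We use it to regard elements of
        $B(S_*(M) \otimes S_*(M))$ as elements of $B(S_*(M \times M))$.
    \item There is a cocycle $U$ of degree $2k$ on $B(S_*(M \times M))$ which
        vanishes on chains supported off $D$, and satisfies
        \begin{equation*}
            U(e_0 \otimes x \otimes y) = x \cdot y
            \quad\text{and}\quad
            U(e_{2k} \otimes o \otimes o) = 1
        \end{equation*}
        whenever $x \cdot y$ is defined and $o$ is a point of $M$.
\end{enumerate}
The cocycle in (c) represents the equivariant Thom class of $D$. It exists because
$2k$ is the lowest degree in which the pair
$(M \times M, M \times M \setminus D)$ has homology. For the last formula,
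restrict $U$ to the set of pairs $(y,-y)$ in a chart centred at $o$. There it is
the Thom class of the sum of $2k$ copies of the tautological line bundle over
$\R P^\infty$, and the top Stiefel--Whitney class of this bundle is nonzero.

\begin{proof}[Proof of Lemma \ref{lem:vk}]
    We begin with an arbitrary solution $s$ and an arbitrary chain drawing $\phi$.
    Let $P$ be the subcomplex of $C_*(X) \otimes C_*(X) \otimes K$ spanned by the
    $\sigma \otimes \tau$ with $\sigma \cap \tau = \emptyset$, and let
    $T = \sum_i \xi^i \otimes \eta^i$. The coefficient of $\sigma \otimes \tau$ in
    $(1+t)T$ is $[\sigma,\tau]$, so $(1+t)T$ is a cycle in $P$. Since $t$ permutes
    the basis of $P$ freely, every $t$-invariant element of $P$ lies in $(1+t)P$.
    We can therefore successively choose $c_i \in P$ of degree $2k-i$ with
    \begin{equation}\label{eq:descent}
        (1+t)c_0 = (1+t)T
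        \quad\text{and}\quad
        (1+t)c_i = \partial c_{i-1} \quad (1 \leq i \leq 2k).
    \end{equation}
    Call such a sequence a \emph{descent} for $s$. Then
    $c = \sum_i e_i \otimes c_i$ is a cycle in $B(P)$. We evaluate $U$ on its
    image under $\phi \otimes \phi$ in two ways.

    For $i \geq 1$, the image of $c_i$ is supported off $D$. So the value is
    \begin{equation*}
        \sum_{\{\sigma,\tau\} \text{ disjoint}} [\sigma,\tau]\; \phi(\sigma) \cdot \phi(\tau).
    \end{equation*}

    For the second evaluation, choose cycles $h$ representing a homogeneous basis
    of $H_*(M;\Z_2)$, with a point $o$ in degree zero. For each $h$, choose a
    cocycle $\theta_h$ on $X$ whose value on a cycle $\alpha$ is the coefficient
    of $[h]$ in $[\phi(\alpha)]$. We may take all but finitely many $\theta_h$ to
    be zero. Since vertices go to odd sums of points, $\theta_o$ is the constant
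    $0$-cocycle $\one$. The chain map $\psi(x) = \sum_h \theta_h(x) h$ agrees with
    $\phi$ on homology. As we are working over a field, it is chain homotopic to
    $\phi$. By (a), we can evaluate $U$ on
    \begin{equation*}
        \sum_i \sum_{h,h'} \langle \theta_h \otimes \theta_{h'}, c_i \rangle\;
            e_i \otimes h \otimes h'
    \end{equation*}
    instead.

    The terms with $i=0$ contribute the value on $c_0$ of the symmetric form
    $\sigma \otimes \tau \mapsto \psi(\sigma) \cdot \psi(\tau)$. The tensor
    $c_0 + T$ is symmetric, and it has zero diagonal by Definition
    \ref{def:solution}(1). So this form takes the same value on $c_0$ as on $T$,
    namely $\sum_i \phi(\xi^i) \cdot \phi(\eta^i)$.

    For $i \geq 1$, the coefficient
    $\langle \theta_h \otimes \theta_{h'}, c_i \rangle$ is symmetric in $h$ and
    $h'$, because $(1+t)c_i$ is a boundary. Also,
    $e_i \otimes (h \otimes h' + h' \otimes h)$ is the boundary of
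    $e_{i+1} \otimes h \otimes h'$. So only the terms with $h=h'$ contribute.
    Writing $u_h = U(e_{2k-2\deg h} \otimes h \otimes h)$, we obtain
    \begin{equation}\label{eq:master}
    \begin{split}
        \sum_{\{\sigma,\tau\} \text{ disjoint}} [\sigma,\tau]\; \phi(\sigma) \cdot \phi(\tau)
        = {}& \sum_{i=1}^q \phi(\xi^i) \cdot \phi(\eta^i)
            + \langle \one \otimes \one, c_{2k} \rangle \\
        & + \sum_{0 < \deg h < k} u_h
            \langle \theta_h \otimes \theta_h, c_{2k-2\deg h} \rangle .
    \end{split}
    \end{equation}

    Apply \eqref{eq:master} to the standard drawing in $\R^{2k}$. This shows that
    \begin{equation}\label{eq:Jdescent}
        J(s) = \langle \one \otimes \one, c_{2k} \rangle
    \end{equation}
    for every solution, in every dimension, and for every descent. Now let
    $\theta$ be a $j$-cocycle with $0<j<k$, and let $\kappa$ be the cap product
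    with $\theta$. The map $\kappa \otimes \kappa$ preserves $P$ and commutes with
    $\partial$ and $t$. It therefore sends $c_0,\ldots,c_{2k-2j}$ to a descent for
    $s \frown \theta$. By \eqref{eq:Jdescent},
    \begin{equation*}
        J(s \frown \theta)
        = \langle \one \otimes \one, (\kappa \otimes \kappa) c_{2k-2j} \rangle
        = \langle \theta \otimes \theta, c_{2k-2j} \rangle .
    \end{equation*}
    Under the hypotheses of the lemma, the last sum in \eqref{eq:master} thus
    vanishes. The left side vanishes because $\phi$ is a picture, and
    \eqref{eq:Jdescent} completes the proof.
\end{proof}

\section{Solutions from stresses}\label{sec:stresses}

In this section we construct a vector space of Heisenberg solutions. We show that
they satisfy the hypothesis of Lemma \ref{lem:vk}, and that every nonzero one has
nonzero central value.

To treat all the main theorems together, we allow the vertices to be coloured. Fix
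positive integers $m_1,\ldots,m_r$ with sum $k+1$, and a vertex set
$V = V_1 \sqcup \cdots \sqcup V_r$, ordered so that each colour class $V_i$ is an
interval. A set of vertices is \emph{balanced} if it has exactly $m_i$ vertices of
each colour $i$. Theorems \ref{thm:kuhnel} and \ref{thm:gks} only need the case
$r=1$, in which every set of $k+1$ vertices is balanced.

Partition $\{1,\ldots,2k+2\}$ into blocks $B_1,\ldots,B_r$ with $|B_i| = 2m_i$.
For $v \in V_i$, let $p_v$ be the vector of length $2k+2$ which has an
indeterminate in each position of $B_i$ and zero elsewhere. All these
indeterminates are distinct, and $K$ is the field of rational functions in them
over $\Z_2$. Any set of vertices with at most $2m_i$ of each colour $i$ gives
linearly independent vectors.

Let $\Lambda$ be the exterior algebra of $K^{2k+2}$. It is commutative, and we
identify $\Lambda^{2k+2}$ with $K$. For $\rho \subseteq V$, put
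$p_\rho = \bigwedge_{v \in \rho} p_v$.

\begin{defn}
    Let $1 \leq d \leq k$. A \emph{$d$-stress} is a $d$-cycle
    $z = \sum_\rho z_\rho\, \rho$ of the full simplex on $V$, with coefficients
    $z_\rho \in \Lambda^{k+1}$, such that each $z_\rho$ is divisible by $p_\rho$.
    We set
    \begin{equation*}
        J(z) = \sum_{\{\rho,\rho'\}} \nu(\rho,\rho')\; z_\rho \wedge z_{\rho'} \in K.
    \end{equation*}
    A $k$-stress is \emph{balanced} if it is supported on balanced faces.
\end{defn}

For a $k$-stress, $z_\sigma = \omega_\sigma p_\sigma$ with $\omega_\sigma \in K$.
Adding vertices to $V$ and indeterminates to $K$ does not change a stress $z$ or
the value $J(z)$, and we will do this when convenient.

For a set $I$ of $k+1$ positions, let $z^I$ be the cycle over $K$ formed by the
$I$th coordinates of $z$. If $z$ is balanced, then $z^I=0$ unless
$|I \cap B_i| = m_i$ for all $i$. Let $\mcI$ be the family of sets $I$ that
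satisfy this condition and contain $1$. Its size is
\begin{equation}\label{eq:q}
    q = \frac{1}{2} \prod_{i=1}^r \binom{2m_i}{m_i}.
\end{equation}

\begin{lemma}\label{lem:construction}
    Let $z$ be a balanced $k$-stress supported on a $k$-complex $X$. Then
    $\xi = (z^I)_{I \in \mcI}$ and $\eta = (z^{I^c})_{I \in \mcI}$ form a
    Heisenberg solution $s_z$ of $X$, and $J(s_z) = J(z)$. If $\theta$ is a
    $j$-cocycle on $X$ with $0<j<k$, then $z \frown \theta$ is a $(k-j)$-stress,
    and $J(s_z \frown \theta) = J(z \frown \theta)$.
\end{lemma}
\begin{proof}
    Condition (3) of Definition \ref{def:solution} holds because $z$ is a cycle.
    Expanding in coordinates gives $[\sigma,\tau] = z_\sigma \wedge z_\tau$. This
    proves that $J(s_z) = J(z)$. It also proves (2), since $p_v \wedge p_v = 0$.

    For (1), let $p'_v$ be $p_v$ with its first coordinate replaced by zero. By
    Laplace expansion, $\xi_\sigma \cdot \eta_\sigma$ is $\omega_\sigma^2$ times
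    the determinant of the $2k+2$ vectors $p_v,p'_v$ with $v \in \sigma$. These
    lie in the span of the $p_v$ and the first basis vector. That span has
    dimension at most $k+2 < 2k+2$, so the determinant is zero.

    Finally, each coefficient $(z \frown \theta)_\rho$ is a sum of terms
    $z_\sigma$ with $\sigma \supset \rho$, so it is divisible by $p_\rho$. The
    last claim follows from the same expansion in coordinates.
\end{proof}

Although $J$ is a quadratic form on stresses, it has no cross terms:

\begin{lemma}\label{lem:additive}
    If $z$ and $z'$ are $d$-stresses and $\lambda \in K$, then
    $J(z+z') = J(z) + J(z')$ and $J(\lambda z) = \lambda^2 J(z)$.
\end{lemma}
\begin{proof}
    The second formula is clear. For the first, consider
    \begin{equation*}
        T = \sum_{\rho,\rho'} (z_\rho \wedge z'_{\rho'})\; \rho \otimes \rho'
          = \sum_{|I|=k+1} z^I \otimes z'^{\,I^c}.
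    \end{equation*}
    The second expression shows that $T$ is a cycle, and the first shows that it
    is supported on pairs of disjoint faces. The standard drawing sends $T$ to a
    cycle in $\R^{2d} \times \R^{2d}$, which must be a boundary. Its class
    relative to the complement of the diagonal is therefore zero. This class is
    $\sum_{\rho,\rho'} \nu(\rho,\rho')\, z_\rho \wedge z'_{\rho'}$, which equals
    $J(z+z') + J(z) + J(z')$.
\end{proof}

\subsection{Stresses of lower dimension}

The next lemma supplies the hypothesis of Lemma \ref{lem:vk}.

\begin{lemma}\label{lem:lower}
    If $z$ is a $d$-stress with $1 \leq d < k$, then $J(z)=0$.
\end{lemma}
\begin{proof}
    Add new vertices $w_1,\ldots,w_{2k+2}$. They have no colour, and their vectors
    have new indeterminates in every position. Call a $d$-stress
    \emph{elementary} if it has the form $\lambda p_\sigma\, \partial\pi$, where
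    $\lambda \in K$, $\pi \subseteq \sigma$, $|\pi| = d+2$, and $|\sigma| = k+1$.
    Since $p_\sigma \wedge p_\sigma = 0$, the form $J$ vanishes on elementary
    stresses. By Lemma \ref{lem:additive}, it suffices to write $z$ as a sum of
    them.

    Let $W_a = \{w_1,\ldots,w_{2k+2-a}\}$. Say that a stress has \emph{height at
    most $a$} if every face in its support consists of at most $a$ old vertices
    together with some vertices of $W_a$. Initially $z$ has height at most $d+1$.
    We show how to lower the height by subtracting elementary stresses.

    Suppose that $z$ has height at most $a \leq d+1$. Let $\rho_0$ be a set of $a$
    old vertices which is contained in some face of the support. Then
    $p_{\rho_0} \neq 0$, so the vectors indexed by $\rho_0 \cup W_a$ form a basis
    of $K^{2k+2}$. For each $d$-face $\rho$ with
    $\rho_0 \subseteq \rho \subseteq \rho_0 \cup W_a$, there is a unique expansion
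    \begin{equation*}
        z_\rho = \sum_\sigma \lambda_{\rho,\sigma}\, p_\sigma,
        \qquad \rho \subseteq \sigma \subseteq \rho_0 \cup W_a, \quad |\sigma| = k+1.
    \end{equation*}
    For fixed $\sigma$, put
    $y_\sigma = \sum_\rho \lambda_{\rho,\sigma}\, (\rho \setminus \rho_0)$. This
    is an element of the augmented chain complex of the simplex
    $\sigma \setminus \rho_0$. No face in the support of $z$ contains $\rho_0$ and
    a further old vertex. So the equation $\partial z = 0$, at the faces
    containing $\rho_0$, says that every $y_\sigma$ is a cycle.

    Since $a \leq d+1 \leq k$, the simplex $\sigma \setminus \rho_0$ is nonempty,
    and its augmented chain complex is exact. Write
    $y_\sigma = \partial y'_\sigma$, and let $\rho_0 * y'_\sigma$ be the chain
    obtained by adding $\rho_0$ to each face of $y'_\sigma$. Then
    $\sum_\sigma p_\sigma\, \partial(\rho_0 * y'_\sigma)$ is a sum of elementary
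    stresses. Subtracting it from $z$ removes all faces containing $\rho_0$. The
    only other faces affected have $a-1$ old vertices, and have their new vertices
    in $W_a \subset W_{a-1}$. Doing this for every $\rho_0$ lowers the height to
    $a-1$ if $a>0$, and leaves zero if $a=0$.
\end{proof}

\subsection{Magic squares and pentagrams in higher dimensions}

We now describe the smallest balanced stresses. Their supports are joins of van
Kampen--Flores complexes, and the parity count in the next proof is the one behind
the nonembeddability of these joins \cite{Gru69}.

\begin{lemma}\label{lem:magic}
    Let $S \subseteq V$ have exactly $2m_i+1$ vertices of each colour $i$. There
    is a $k$-stress $z_S$ with the following properties.
    \begin{enumerate}[(a)]
        \item Its support consists of all the balanced subsets of $S$.
        \item $J(z_S)$ is a polynomial in the coordinates of the vectors $p_v$,
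            $v \in S$.
        \item For every balanced $\sigma \subset S$, this polynomial has a
            monomial in which, for each $v \in \sigma$, some coordinate of $p_v$
            has odd exponent.
    \end{enumerate}
\end{lemma}
\begin{proof}
    Put $S_i = S \cap V_i$. For $v \in S_i$, let $\ell_v \neq 0$ be the
    determinant of the vectors $p_u$, $u \in S_i \setminus \{v\}$, restricted to
    the positions in $B_i$. By Cramer's rule, $\sum_{v \in S_i} \ell_v p_v = 0$.
    Define
    \begin{equation*}
        z_S = \sum_{\sigma \subset S \text{ balanced}}
            \Big(\prod_{v \in \sigma} \ell_v\Big)\, p_\sigma\; \sigma .
    \end{equation*}
    If $\rho$ is obtained from a balanced subset of $S$ by deleting a vertex of
    colour $i$, then the coefficient of $\rho$ in $\partial z_S$ is a multiple of
    $p_\rho \wedge \sum_{v \in S_i} \ell_v p_v = 0$. So $z_S$ is a stress
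    satisfying (a).

    Two disjoint balanced subsets $\sigma,\tau$ of $S$ omit exactly one vertex
    $v_i$ from each $S_i$, and $p_\sigma \wedge p_\tau = \prod_i \ell_{v_i}$. Each
    alternating pair thus contributes $\prod_{v \in S} \ell_v$ to $J(z_S)$. For
    each choice of $v_1,\ldots,v_r$, the remaining vertices split into an
    alternating pair in exactly one way. Both faces in this pair are balanced,
    because the colour classes are intervals. Hence the number of alternating
    pairs is $\prod_i (2m_i+1)$, which is odd. We conclude that
    \begin{equation}\label{eq:product}
        J(z_S) = \prod_{v \in S} \ell_v ,
    \end{equation}
    proving (b).

    Different colours use different indeterminates, so for (c) we can consider one
    factor $\prod_{v \in S_i} \ell_v$ at a time. Write $m=m_i$, and list $S_i$ as
    $u_1,\ldots,u_{2m+1}$, with the vertices of $\sigma$ in the even places. Let
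    $x_{a,1},\ldots,x_{a,2m}$ be the indeterminates in $p_{u_a}$. Order monomials
    lexicographically, with
    $x_{1,1} > x_{1,2} > \cdots > x_{2,1} > x_{2,2} > \cdots$. The leading
    monomial of a maximal minor of $(x_{a,t})$ is its diagonal. For $\ell_{u_a}$
    this is $\prod_{t<a} x_{t,t} \prod_{t \geq a} x_{t+1,t}$. So the leading
    monomial of $\prod_a \ell_{u_a}$ is
    \begin{equation*}
        \prod_{t=1}^{2m} x_{t,t}^{\,2m+1-t}\; x_{t+1,t}^{\,t}.
    \end{equation*}
    The exponent of $x_{t,t}$ is odd for every even $t$, which proves (c).
\end{proof}

\begin{example}
    Let $k=1$. With one colour, $z_S$ is supported on $K_5$ and $q=3$. Specialize
    its five vectors to the standard basis of $\Z_2^4$ and the sum of that basis.
    Then every $\ell_v$ is $1$, and Proposition \ref{prop:group} gives a
    homomorphism to $\Heis_3(\Z_2)$ in which $J$ survives. This is the magic
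    pentagram, whose connection with Pl\"ucker coordinates is discussed in
    \cite{LPS13}. With two colours, $z_S$ is supported on $K_{3,3}$ and $q=2$.
    Using the three nonzero vectors of $\Z_2^2$ on each side gives the magic
    square. The group $\Heis_q(\Z_2)$ is the central product of $q$ dihedral
    groups of order eight, so these are the groups found in \cite{CS17} and used
    in \cite[Proposition 4.5]{PRSS22}.
\end{example}

Every balanced stress is a linear combination of these stresses once we add a few
vertices. This lets us prove the main property of $J$.

\begin{prop}\label{prop:anisotropy}
    If $z$ is a nonzero balanced $k$-stress, then $J(z) \neq 0$.
\end{prop}
\begin{proof}
    Add a set $W_i$ of $m_i+1$ new vertices to each colour class, keeping the
    classes as intervals, and let $W = \bigcup_i W_i$.

    We claim that a balanced $k$-stress $y$ is zero if it vanishes on all faces
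    disjoint from $W$. Otherwise, choose $\sigma$ in its support with
    $|\sigma \cap W|$ as small as possible. Pick $w \in \sigma \cap W$, say of
    colour $i$, and put $\rho = \sigma \setminus \{w\}$. Every face of the support
    that contains $\rho$ has the form $\rho \cup \{v\}$, where $v$ has colour $i$.
    By minimality, $v \in W_i$. The set $\rho \cup W_i$ has at most
    $(m_i-1)+(m_i+1) = 2m_i$ vertices of colour $i$, so its vectors are linearly
    independent. Hence the elements $p_{\rho \cup \{v\}}$, for
    $v \in W_i \setminus \rho$, are linearly independent. The coefficient of
    $\rho$ in $\partial y$ is therefore nonzero, a contradiction.

    For a balanced face $\sigma$ disjoint from $W$, the only face in the support
    of $z_{\sigma \cup W}$ that is disjoint from $W$ is $\sigma$ itself. By the
    claim,
    \begin{equation*}
        z = \sum_\sigma \lambda_\sigma\, z_{\sigma \cup W},
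    \end{equation*}
    where $\sigma$ runs over the support of $z$ and each $\lambda_\sigma \in K$ is
    nonzero. Lemma \ref{lem:additive} now gives
    \begin{equation}\label{eq:sumsquares}
        J(z) = \sum_\sigma \lambda_\sigma^2\, J(z_{\sigma \cup W}).
    \end{equation}

    Fix $\sigma$ in the support. For each $v \in \sigma$, choose a coordinate
    $x_v$ of $p_v$ with odd exponent in the monomial given by Lemma
    \ref{lem:magic}(c) for $S = \sigma \cup W$. Let
    $D_\sigma = \prod_{v \in \sigma} \partial/\partial x_v$. This operator does
    not annihilate that monomial, and it sends distinct monomials to distinct
    monomials or to zero. So $D_\sigma J(z_{\sigma \cup W}) \neq 0$. Any other
    face $\tau$ in the support misses some $v \in \sigma$. The polynomial
    $J(z_{\tau \cup W})$ does not involve $x_v$, so it is annihilated by
    $D_\sigma$. In characteristic two, derivations commute with multiplication by
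    squares. Applying $D_\sigma$ to \eqref{eq:sumsquares}, we get
    \begin{equation*}
        D_\sigma J(z) = \lambda_\sigma^2\, D_\sigma J(z_{\sigma \cup W}) \neq 0. \qedhere
    \end{equation*}
\end{proof}

\section{Face numbers of complexes with pictures}\label{sec:proofs}

In this section we prove the results stated in the introduction. They all follow
from one bound on the dimension of a space of stresses.

\begin{theorem}\label{thm:stress}
    Let $X$ be a $k$-complex whose $k$-faces are balanced, and let $\phi$ be a
    picture of $X$ in $M$. Let $\beta \leq \beta_k(M)$ be the rank of the form
    $(x,y) \mapsto \phi(x) \cdot \phi(y)$ on the $k$-cycles of $X$. Then the space
    of $k$-stresses supported on $X$ has dimension at most $q\beta$ over $K$,
    where $q$ is given by \eqref{eq:q}.
\end{theorem}
\begin{proof}
    Let $R$ be the radical of this form on the $k$-cycles of $X$ with coefficients
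    in $K$. It has codimension $\beta$. Requiring that $z^I \in R$ for all
    $I \in \mcI$ therefore imposes at most $q\beta$ linear conditions on a stress
    $z$. Suppose that $z$ satisfies these conditions. By Lemmas
    \ref{lem:construction} and \ref{lem:lower}, we can apply Lemma \ref{lem:vk} to
    $s_z$, and we find that
    \begin{equation*}
        J(z) = \sum_{I \in \mcI} \phi(z^I) \cdot \phi(z^{I^c}) = 0.
    \end{equation*}
    Proposition \ref{prop:anisotropy} implies that $z=0$.
\end{proof}

With one colour we have $q = \binom{2k+1}{k+1}$, and with $k+1$ colours we have
$q = 2^k$. It remains to count stresses.

\begin{proof}[Proof of Theorem \ref{thm:kuhnel}]
    Use one colour, and let $W$ consist of $k+2$ of the $n+1$ vertices. There are
    $\binom{n-k-1}{k+1}$ faces $\sigma$ of dimension $k$ disjoint from $W$. The
    stresses $z_{\sigma \cup W}$ are linearly independent, since each $\sigma$
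    lies in the support of exactly one of them. Now apply Theorem
    \ref{thm:stress}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gks}]
    Use one colour. A chain $\sum_\sigma \omega_\sigma p_\sigma\, \sigma$ on $X$
    has $f_k(X)$ free parameters. The coefficient of a $(k-1)$-face $\rho$ in its
    boundary lies in $p_\rho \wedge K^{2k+2}$, which has dimension $k+2$. So the
    space of stresses has dimension at least $f_k(X) - (k+2) f_{k-1}(X)$, and
    Theorem \ref{thm:stress} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:balanced}]
    Use the given $k+1$ colours, with every $m_i=1$. If a $(k-1)$-face $\rho$
    misses colour $i$, then its coefficient in the boundary lies in
    $p_\rho \wedge K^{B_i}$, which has dimension $2$. So the space of stresses has
    dimension at least $f_k(X) - 2f_{k-1}(X)$. For a join, let $W$ consist of two
    vertices of each colour. As in the proof of Theorem \ref{thm:kuhnel}, the
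    stresses $z_{\sigma \cup W}$ are linearly independent, and there are
    $\prod_i (n_i-2)$ of them. Both inequalities follow from Theorem
    \ref{thm:stress}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
    An independently even drawing is a picture, and the surface has $\beta_1 = g$.
    With one colour, the boundary of $\sum_e \omega_e p_e\, e$ lies in
    $\bigoplus_v p_v \wedge K^4$, which has dimension $3n$. The coefficients of a
    boundary sum to zero in $\Lambda^2$. Since $n \geq 3$, the summation map from
    $\bigoplus_v p_v \wedge K^4$ to the six-dimensional space $\Lambda^2$ is
    surjective. So there are at most $3n-6$ independent equations, and Theorem
    \ref{thm:stress} gives $|E(G)| - (3n-6) \leq 3g$.

    If $G$ is bipartite, use two colours. The boundary now lies in a space of
    dimension $2n$. One colour class has at least two vertices, so summation maps
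    this space onto the four-dimensional space $K^{B_1} \wedge K^{B_2}$. Hence
    $|E(G)| - (2n-4) \leq 2g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:genus}]
    We may assume that the graph is nonplanar. By Theorem \ref{thm:euler}, an
    independently even drawing of $K_n$ needs Euler genus at least
    $(n-3)(n-4)/6$, and one of $K_{m,n}$ needs Euler genus at least
    $(m-2)(n-2)/2$. By the theorems of Ringel and of Ringel and Youngs (see
    \cite[Section 4.4]{MT01}), the Euler genus of each graph is the ceiling of
    this number, and its genus is the ceiling of half this number. Since
    embeddings are independently even drawings, the bounds are attained.
\end{proof}

\subsection{Two further consequences}

For graphs, the same dimension count can be carried out inside the graph incidence
group. Arkhipov's theorem determines when $J=1$. The next corollary bounds how far
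$J$ is from being trivial.

\begin{cor}
    Let $G$ be a connected simple graph with $n \geq 3$ vertices, and suppose that
    $\sum_v b(v)=1$. If $J$ is a product of $g$ squares in $\Gamma(G,b)$, then $G$
    has at most $3(n-2+g)$ edges.
\end{cor}
\begin{proof}
    Write $J = w_1^2 \cdots w_g^2$, and use one colour. For a stress $z$ on $G$,
    apply Proposition \ref{prop:group} to $s_z$, and let $(\xi_i,\eta_i,a_i)$ be
    the image of $w_i$. Then $J(z) = \sum_i \xi_i \cdot \eta_i$. Each
    $\xi_i \in K^3$ depends linearly on $z$, and by Proposition
    \ref{prop:anisotropy} they all vanish only when $z=0$. So the space of
    stresses has dimension at most $3g$. Its dimension is at least
    $|E(G)| - (3n-6)$, as shown above.
\end{proof}

Because pictures are defined by chain maps, Theorem \ref{thm:kuhnel} also gives a
Helly-type theorem, by the standard argument used in \cite{GPP17,PT24}. For fixed
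$k$, the resulting bound on the number of sets grows like $\beta_k(M)^{1/(k+1)}$.

\begin{cor}
    Let $F_0,\ldots,F_n$ be subsets of $M$, where $n \geq k+1$ and inequality
    \eqref{eq:kuhnel} fails. Suppose that the intersection of every nonempty
    proper subfamily is nonempty and has trivial reduced $\Z_2$-homology in
    degrees less than $k$. Then $F_0 \cap \cdots \cap F_n \neq \emptyset$.
\end{cor}
\begin{proof}
    For a face $\sigma$ of $\Delta_n^{(k)}$, let
    $F_\sigma = \bigcap_{i \notin \sigma} F_i$. By induction on dimension, the
    hypotheses give a chain map $\phi$ which sends vertices to points, with each
    $\phi(\sigma)$ supported in $F_\sigma$. If $\sigma$ and $\tau$ are disjoint,
    then $F_\sigma \cap F_\tau$ is the intersection of the whole family. If this
    were empty, $\phi$ would be a picture, contradicting Theorem \ref{thm:kuhnel}.
\end{proof}

\section{Open problems}\label{sec:open}

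The two bounds in Theorem \ref{thm:euler} come from the magic pentagram and the
magic square. For embedded graphs, Euler's formula gives a stronger bound as the
girth increases, but we do not have corresponding spaces of solutions.

\begin{problem}
    Let $G$ be a graph with $n$ vertices and finite girth $\gamma$ which has an
    independently even drawing on a surface of Euler genus $g$. Does $G$ have at
    most $\gamma(n-2+g)/(\gamma-2)$ edges?
\end{problem}

Theorem \ref{thm:stress} uses only the rank of the intersection form. For
embeddings the type of the form also matters. For instance, $K_7$ embeds in the
torus but not in the Klein bottle, although both have $\beta_1=2$.

\begin{problem}
    For which $n$, $k$, and $M$ with equality in \eqref{eq:kuhnel} does
    $\Delta_n^{(k)}$ have a picture in $M$?
\end{problem}

\begin{thebibliography}{GMP+17}

\bibitem[Adi18]{Adi18}
Karim Adiprasito.
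\newblock Combinatorial {L}efschetz theorems beyond positivity.
\newblock arXiv:1812.10454, 2018.

\bibitem[APP21]{APP21}
Karim Adiprasito, Stavros~A. Papadakis, and Vasiliki Petrotou.
\newblock Anisotropy, biased pairings, and the {L}efschetz property for
pseudomanifolds and cycles.
\newblock arXiv:2101.07245, 2021.

\bibitem[Ark12]{Ark12}
Alex Arkhipov.
\newblock Extending and characterizing quantum magic games.
\newblock arXiv:1209.3819, 2012.

\bibitem[Bry72]{Bry72}
John~L. Bryant.
\newblock Approximating embeddings of polyhedra in codimension three.
\newblock {\em Trans. Amer. Math. Soc.}, 170, 1972.

\bibitem[CS17]{CS17}
Andrea Coladangelo and Jalex Stark.
\newblock Robust self-testing for linear constraint system games.
\newblock arXiv:1709.09267, 2017.

\bibitem[Dol80]{Dol80}
Albrecht Dold.
\newblock {\em Lectures on Algebraic Topology}.
\newblock Springer, second edition, 1980.

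\bibitem[DS22]{DS22}
Sviatoslav Dzhenzher and Arkadiy Skopenkov.
\newblock A quadratic estimation for the {K}\"uhnel conjecture on embeddings.
\newblock arXiv:2208.04188, 2022.

\bibitem[FK19a]{FK19a}
Radoslav Fulek and Jan Kyn\v{c}l.
\newblock Counterexample to an extension of the {H}anani--{T}utte theorem on the
surface of genus 4.
\newblock {\em Combinatorica}, 39, 2019.

\bibitem[FK19b]{FK19b}
Radoslav Fulek and Jan Kyn\v{c}l.
\newblock $\Z_2$-genus of graphs and minimum rank of partial symmetric matrices.
\newblock arXiv:1903.08637, 2019.

\bibitem[FK22]{FK22}
Radoslav Fulek and Jan Kyn\v{c}l.
\newblock The $\Z_2$-genus of {K}uratowski minors.
\newblock {\em Discrete Comput. Geom.}, 68, 2022. arXiv:1803.05085.

\bibitem[FKT94]{FKT94}
Michael~H. Freedman, Vyacheslav~S. Krushkal, and Peter Teichner.
\newblock Van {K}ampen's embedding obstruction is incomplete for 2-complexes in
$\R^4$.
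\newblock {\em Math. Res. Lett.}, 1, 1994.

\bibitem[GMP+17]{GMP17}
Xavier Goaoc, Isaac Mabillard, Pavel Pat\'ak, Zuzana Pat\'akov\'a, Martin Tancer,
and Uli Wagner.
\newblock On generalized {H}eawood inequalities for manifolds: a van
{K}ampen--{F}lores-type nonembeddability result.
\newblock {\em Israel J. Math.}, 222, 2017.

\bibitem[GPP+17]{GPP17}
Xavier Goaoc, Pavel Pat\'ak, Zuzana Pat\'akov\'a, Martin Tancer, and Uli Wagner.
\newblock Bounding {H}elly numbers via {B}etti numbers.
\newblock In {\em A Journey Through Discrete Mathematics}. Springer, 2017.

\bibitem[Gr\"u69]{Gru69}
Branko Gr\"unbaum.
\newblock Imbeddings of simplicial complexes.
\newblock {\em Comment. Math. Helv.}, 44, 1969.

\bibitem[Gr\"u70]{Gru70}
Branko Gr\"unbaum.
\newblock Higher-dimensional analogs of the four-color problem and some
inequalities for simplicial complexes.
\newblock {\em J. Combin. Theory}, 8, 1970.

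\bibitem[Kal02]{Kal02}
Gil Kalai.
\newblock Algebraic shifting.
\newblock In {\em Computational Commutative Algebra and Combinatorics}, Adv. Stud.
Pure Math. 33, 2002.

\bibitem[KNN16]{KNN16}
Gil Kalai, Eran Nevo, and Isabella Novik.
\newblock Bipartite rigidity.
\newblock {\em Trans. Amer. Math. Soc.}, 368, 2016.

\bibitem[KX23]{KX23}
Kalle Karu and Elizabeth Xiao.
\newblock On the anisotropy theorem of {P}apadakis and {P}etrotou.
\newblock {\em Algebraic Combinatorics}, 6, 2023.

\bibitem[K\"uh94]{Kuh94}
Wolfgang K\"uhnel.
\newblock Manifolds in the skeletons of convex polytopes, tightness, and
generalized {H}eawood inequalities.
\newblock In {\em Polytopes: Abstract, Convex and Computational}. Kluwer, 1994.

\bibitem[LPS13]{LPS13}
P\'eter L\'evay, Michel Planat, and Metod Saniga.
\newblock Grassmannian connection between three- and four-qubit observables,
{M}ermin's contextuality and black holes.
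\newblock {\em J. High Energy Phys.}, 2013.

\bibitem[May70]{May70}
J.~Peter May.
\newblock A general algebraic approach to {S}teenrod operations.
\newblock In {\em The Steenrod Algebra and its Applications}, Lecture Notes in
Math. 168. Springer, 1970.

\bibitem[MT01]{MT01}
Bojan Mohar and Carsten Thomassen.
\newblock {\em Graphs on Surfaces}.
\newblock Johns Hopkins University Press, 2001.

\bibitem[Par18]{Par18}
Salman Parsa.
\newblock On the links of vertices in simplicial $d$-complexes embeddable in the
{E}uclidean $2d$-space.
\newblock {\em Discrete Comput. Geom.}, 59, 2018.

\bibitem[PP20]{PP20}
Stavros~A. Papadakis and Vasiliki Petrotou.
\newblock The characteristic 2 anisotropicity of simplicial spheres.
\newblock arXiv:2012.09815, 2020.

\bibitem[PRSS22]{PRSS22}
Connor Paddock, Vincent Russo, Turner Silverthorne, and William Slofstra.
\newblock Arkhipov's theorem, graph minors, and linear system nonlocal games.
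\newblock arXiv:2205.04645, 2022.

\bibitem[PT24]{PT24}
Pavel Pat\'ak and Martin Tancer.
\newblock Embeddings of $k$-complexes into $2k$-manifolds.
\newblock {\em Discrete Comput. Geom.}, 71, 2024.

\bibitem[S\v{S}13]{SS13}
Marcus Schaefer and Daniel \v{S}tefankovi\v{c}.
\newblock Block additivity of $\Z_2$-embeddings.
\newblock In {\em Graph Drawing}, Lecture Notes in Comput. Sci. 8242. Springer,
2013.

\bibitem[TWW95]{TWW95}
Tiong-Seng Tay, Neil White, and Walter Whiteley.
\newblock Skeletal rigidity of simplicial complexes, {I}.
\newblock {\em European J. Combin.}, 16, 1995.

\end{thebibliography}

\end{document}
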